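\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathsf Y}
\newcommand{\tY}{\widetilde{\mathsf Y}}
\newcommand{\Yhg}{Y_\hbar(\g)}
\newcommand{\RR}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfB}{\mathbf B}
\newcommand{\bfI}{\mathbf I}
\newcommand{\sfr}{\mathsf r}
\newcommand{\DD}{\Delta^{\mathrm D}}
\newcommand{\dt}[1]{\otimes^{\mathrm D}_{#1}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\hc}{\operatorname{hc}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
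\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\flip}{(1\,2)}
\newcommand{\ser}{[\![s^{-1}]\!]}
\newcommand{\lau}{(\!(s^{-1})\!)}

\title{The meromorphic $R$--matrix of a Kac--Moody Yangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be any symmetrisable Kac--Moody algebra, and $\Y$ its Yangian modulo
the kernel of the shuffle map. We prove that there is a unique lower triangular
twist $\RR^-(s)$ which makes the deformed Drinfeld coproduct of $\Y$ polynomial
in $s$. This yields a standard coproduct on $\Y$, and a rational solution of the
Yang--Baxter equation on every simple module in category $\cO$. We show that
$\cO$ has a meromorphic braiding if and only if the $q$--Cartan matrix of $\g$
has a two--sided inverse with entries in $\Z[\![q,q^{-1}]\!]$. This holds in all
simply--laced types, and fails for a hyperbolic algebra of rank $3$. We also
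prove that the coproduct formula of Guay--Nakajima--Wendlandt fails in every
indefinite type. The algebra $\Y$ agrees with Drinfeld's in finite and
simply--laced types, and the twist does not exist for Drinfeld's algebra when
the two differ.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}\label{ss:source}
Let $\g$ be a symmetrisable Kac--Moody algebra, $\hbar\in\C^\times$, and $\Yhg$
the Yangian in Drinfeld's loop presentation \cite{Dr2}. It has shift
automorphisms $\tau_s$ and a deformed Drinfeld coproduct $\DD_s$, which is a
Laurent series in $s^{-1}$ \cite{GTL,GTLW}. If $\dim\g<\infty$, it also has a
standard coproduct $\Delta$, and Gautam, Toledano Laredo and Wendlandt proved
the following.

\begin{thm}\cite[Thms.~4.1 and 7.1]{GTLW}
Assume that $\dim\g<\infty$.
\begin{enumerate}
\item A unique lower triangular series $\RR^-(s)$ conjugates
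$(\tau_s\otimes1)\Delta$ to $\DD_s$. On finite--dimensional representations it
is rational and satisfies a cocycle equation.
\item These representations have two meromorphic braidings, of the form
$\RR^-_{21}(-s)^{-1}\RR^{0,\uparrow/\downarrow}(s)\RR^-(s)$. They are related by
unitarity and have a common asymptotic expansion.
\end{enumerate}
\end{thm}

\subsection{}
Appel, Gautam and Wendlandt \cite{AGW} extended this to category $\cO$ for $\g$
affine, not of type $A_1^{(1)}$ or $A_2^{(2)}$. Both proofs start from the
formula
\begin{equation}\label{eq:GNW}
\Delta(t_{i,1})=t_{i,1}\otimes1+1\otimes t_{i,1}+\hbar[\xi_{i,0}\otimes1,\Omega^-]
\end{equation}
where $\Omega^-$ is the part of the Casimir tensor in
$\prod_{\beta>0}\g_{-\beta}\otimes\g_\beta$. Guay, Nakajima and Wendlandt
\cite{GNW} proved that \eqref{eq:GNW} defines a coproduct in these types, and
expected it to do so for every $\g$. The lack of a coproduct in indefinite type
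is one of the two obstacles to a general theory listed in \cite[\S1.3]{AGW}.

Two other lines of work are close to ours. Stable envelopes give coproducts and
$R$--matrices for Yangians which are defined geometrically, on modules coming
from geometry \cite{MO,COZZ}. In the trigonometric setting, Negu\c t \cite{Ne2}
constructed a Drinfeld--Jimbo type coproduct on general quantum loop algebras,
using slope subalgebras.

\subsection{}
This paper treats all $\g$. We work with the \emph{reduced Yangian} $\Y$, the
quotient of $\Yhg$ by the kernel of the shuffle map (see \ref{ss:reduced}). The
two algebras have the same simple modules in $\cO$. Our first result constructs
the twist and the coproduct simultaneously.

\begin{thm}
Let $\g$ be any symmetrisable Kac--Moody algebra.
\begin{enumerate}
\item There is a unique lower triangular series
$\RR^-(s)=1+\hbar\sfr/s+O(s^{-2})$ such that $\RR^-(s)^{-1}\DD_s(y)\RR^-(s)$ is
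polynomial in $s$ for all $y\in\Y$.
\item The value at $s=0$ is a coassociative coproduct $\Delta$. It is given by
\eqref{eq:GNW}, with $\sfr$ in place of $\Omega^-$.
\item On category $\cO$, $\RR^-(s)$ is rational and satisfies the cocycle
equation.
\item Every simple module in $\cO$ carries a rational solution of the quantum
Yang--Baxter equation (QYBE) which intertwines $\Delta$ and its opposite.
\end{enumerate}
\end{thm}

These are Theorems \ref{ss:main} and \ref{ss:simple}. In finite type, (4) is
Drinfeld's theorem \cite[Thm.~4]{Dr1}.

\subsection{}
One might expect the second part of Theorem \ref{ss:source} to extend to all
$\g$ as well. It does not, and we determine exactly when it does. Let
$\bfA=(a_{ij})$ be the Cartan matrix, $(b_{ij})=(d_ia_{ij})$ its symmetrisation,
and
\[\bfB(q)=\left(q^{b_{ij}}-q^{-b_{ij}}\right)\]

\begin{thm}
The category $\cO$ of $\Y$ has a meromorphic braiding if and only if there is a
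matrix $C$ with entries in $\Z[\![q,q^{-1}]\!]$ such that $\bfB C=1=C\bfB$.
\end{thm}

The condition holds if $\min(|a_{ij}|,|a_{ji}|)\leq1$ for all $i\neq j$, and in
rank $2$ except for $A_1^{(1)}$. It fails for $A_1^{(1)}$, and for the rank $3$
matrix with $a_{ij}=-2$ for all $i\ne j$. Theorem \ref{ss:braid} gives the full
statement, including unitarity and asymptotics.

\subsection{}
The two changes made above, from $\Omega^-$ to $\sfr$ and from $\Yhg$ to $\Y$,
are both unavoidable.

\begin{thm}\hfill
\begin{enumerate}
\item If $\g$ is indecomposable of indefinite type, then $\sfr\neq\Omega^-$, and
\eqref{eq:GNW} does not define a coproduct on $\Y$ or on $\Yhg$.
\item A twist $\RR^-(s)$ exists for $\Yhg$ if and only if $\Yhg=\Y$. This
equality holds in finite type, in the affine types treated in \cite{AGW}, and in
all simply--laced types. It fails in rank $2$ if $a_{12}=a_{21}=-3$.
\end{enumerate}
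\end{thm}

These are Theorems \ref{ss:GNW} and \ref{ss:compare}. In particular, for every
simply--laced $\g$, such as $E_{10}$, Drinfeld's algebra itself has a coproduct
and meromorphic $R$--matrices.

\subsection{}
The idea behind the twist is as follows. Requiring polynomiality on a Verma
module in the second tensor factor determines one candidate for $\RR^-(s)$. A
dual Verma module in the first factor determines another. The triangular
decomposition forces the two to agree, and this places $\RR^-(s)$ in
$\Y^-\otimes\Y^+$.

We borrow several ideas. The Gauss decomposition, the recursion for $\RR^-(s)$
and the abelian $R$--matrix come from \cite{GTL,GTLW}. Our derivations $D_h$ play
the role of the operators $\ad\operatorname{T}(h)$ of \cite{AGW}, where Laplace
transforms are also used to construct $\RR^0$. Defining an algebra through the
shuffle map goes back to Enriquez \cite{En} and Negu\c t \cite{Ne1}.
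Characterising a triangular operator by regularity and decay is modelled on
stable envelopes \cite{MO}. Degree bounds like those of \ref{ss:coassoc} and
\ref{ss:extra} are used in \cite{JN} to describe BPS Lie algebras. For symmetric
$\g$, the inequality $\sfr\ne\Omega^-$ is suggested by the fact that the
Maulik--Okounkov Lie algebra is in general larger than $\g$ \cite{BD,SV}.

\subsection{}
Three questions are left open. We do not classify the $\g$ for which $\Yhg=\Y$.
We give asymptotic expansions only when $\det\bfA\neq0$ and $\det\bfB$ has
leading coefficient $\pm1$. Finally, our non--existence result concerns all of
$\cO$, and we make no such claim for its integrable subcategory.

\subsection{Outline of the paper}
Sections \ref{se:Y} and \ref{se:D} introduce $\Y$ and its Drinfeld coproduct.
Section \ref{se:R-} constructs $\RR^-(s)$ and $\Delta$. The abelian and the full
$R$--matrices are the subject of Sections \ref{se:R0} and \ref{se:R}. Section
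\ref{se:GNW} disproves \eqref{eq:GNW} in indefinite type. Appendix \ref{se:app}
compares $\Y$ with $\Yhg$.

\section{The Yangian $\Y$}\label{se:Y}

\subsection{}
Let $(\h,\{\alpha_i\},\{h_i\})_{i\in\bfI}$ be a realisation of $\bfA$
\cite{Kac}, and $d_i$ positive integers such that
$b_{ij}=d_ia_{ij}=(\alpha_i,\alpha_j)$ is symmetric. Let $\h'$ be the span of the
$h_i$, and $Q_+=\sum_i\Z_{\geq0}\alpha_i$. Fix $\rho^\vee\in\h$ with
$\alpha_i(\rho^\vee)=1$ for all $i$, so that $\beta(\rho^\vee)=\hgt\beta$. Set
\[\zeta_{ij}(u)=\frac{u+\hbar b_{ij}/2}{u}\qquad\text{and}\qquad
\phi_{ij}(u)=\frac{\zeta_{ij}(u)}{\zeta_{ji}(-u)}
=\frac{u+\hbar b_{ij}/2}{u-\hbar b_{ij}/2}\]
Note that $\phi_{ij}(u)\phi_{ji}(-u)=1$. We write $y^{(a)}$ for $y$ placed in the
$a$th tensor factor, $\square y=y^{(1)}+y^{(2)}$, and $\Res_u$ for the
coefficient of $u^{-1}$.

\subsection{The algebra $\tY$}
Let $\Y^0$ be the polynomial algebra on $\h$ and variables $\xi_{i,r}$, $r\geq1$.
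Set $\xi_{i,0}=d_ih_i$ and
\[\xi_i(u)=1+\hbar\sum_{r\geq0}\xi_{i,r}u^{-r-1}\qquad
t_i(u)=\log\xi_i(u)=\hbar\sum_{r\geq0}t_{i,r}u^{-r-1}\]
The algebra $\tY$ is generated by $\Y^0$ and elements $x_i^\pm[f]$, linear in
$f\in\C[v]$, subject to $[h,x_j^\pm[f]]=\pm\alpha_j(h)x_j^\pm[f]$ and
\begin{align}
\xi_i(u)\,x_j^\pm[f]&=x_j^\pm\left[f(v)\phi_{ij}(u-v)^{\pm1}\right]\xi_i(u)
\label{eq:xix}\\
\left[x_i^+[f_1],x_j^-[f_2]\right]&=\delta_{ij}\hbar^{-1}\Res_uf_1(u)f_2(u)\xi_i(u)
\label{eq:xx}
\end{align}
Put $x^\pm_{i,r}=x_i^\pm[v^r]$. The Yangian $\Yhg$ is the quotient of $\tY$ by
\begin{gather}
[x^\pm_{i,r+1},x^\pm_{j,k}]-[x^\pm_{i,r},x^\pm_{j,k+1}]
=\pm\tfrac{\hbar b_{ij}}2(x^\pm_{i,r}x^\pm_{j,k}+x^\pm_{j,k}x^\pm_{i,r})
\label{eq:quad}\\
\sum_{\sigma\in\mathfrak S_m}\ad x^\pm_{i,r_{\sigma(1)}}\cdots
\ad x^\pm_{i,r_{\sigma(m)}}\,x^\pm_{j,k}=0\qquad(i\neq j,\ m=1-a_{ij})
\label{eq:serre}
\end{gather}

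By \eqref{eq:xix}, $\h$ and the $t_{i,r}$ act on the free algebra on the
$x^\pm_{i,r}$ by commuting derivations. These preserve the span of the relations
\eqref{eq:xx}. The diamond lemma therefore gives
$\tY=\F^-\otimes\Y^0\otimes\F^+$, where $\F^\pm$ is free on the $x^\pm_{i,r}$.
Let $\omega$ be the anti--involution which fixes $\Y^0$ and exchanges
$x_i^\pm[f]$.

\subsection{The shuffle map}
For a word $w=(i_1,\dots,i_n)$, define $x^\pm_w[f]$ for $f\in\C[u_1,\dots,u_n]$
by linearity from
$x_w^\pm[u_1^{r_1}\cdots u_n^{r_n}]=x^\pm_{i_1,r_1}\cdots x^\pm_{i_n,r_n}$. Give
$u_a$ the colour $i_a$, and let $\beta=\sum_a\alpha_{i_a}$. Let $\Sym$ denote the
sum over colour--preserving permutations. The ring $\Lambda_\beta$ of invariant
polynomials acts on $\F^\pm_{\pm\beta}$ by multiplying $f$. Set
\[\sh\left(x_w^+[f]\right)=\Sym\Big(f\prod_{a<b}\zeta_{i_ai_b}(u_a-u_b)\Big)\]
and $\sh=\sh\circ\,\omega$ on $\F^-$. For all words of weight $\beta$, we regard
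this as a function of one fixed set of coloured variables. Its poles are simple,
and lie on diagonals $u_a=u_b$ with $i_a\neq i_b$. The map $\sh$ is
$\Lambda_\beta$--linear, and $\sh(EE')$ is the shuffle product of $\sh E$ and
$\sh E'$. Its kernel $N^\pm\subset\F^\pm$ is therefore a two--sided ideal, stable
under $\ad\Y^0$.

For $E=x_w^+[f]$, commuting $\xi_j(u)$ to the left gives
\begin{equation}\label{eq:comm}
\left[E,x_j^-[p]\right]=\hbar^{-1}\Res_up(u)\xi_j(u)E_j(u)
\end{equation}
where
$E_j(u)=\sum_{a:i_a=j}x^+_{w\setminus a}\big[f|_{u_a=u}\prod_{b<a}\phi_{i_bj}(u_b-u)\big]$
is expanded at $u=\infty$. From the definitions,
\begin{equation}\label{eq:Ej}
\sh E_j(u)=\sh(E)\Big/\prod_b\zeta_{ji_b}(u-u_b)
\end{equation}
Here $u$ is one variable of colour $j$, and the $u_b$ are all the others.

\subsection{The reduced Yangian}\label{ss:reduced}
Let $\Y$ be the quotient of $\tY$ by the ideal generated by $N^\pm$.

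\begin{prop}\hfill
\begin{enumerate}
\item $\Y=\Y^-\otimes\Y^0\otimes\Y^+$, where $\Y^\pm=\F^\pm/N^\pm$.
\item $E\in\Y^+_\beta$ commutes with $x^-_{j,0}$ if and only if
$\sh(E)=O(u^{-2})$ in each variable $u$ of colour $j$.
\item $\Y$ is a quotient of $\Yhg$, and $\g$ embeds in $\Y$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \eqref{eq:comm} and \eqref{eq:Ej}, $[N^+,x_j^-[p]]\subset\Y^0N^+$. Hence
$\F^-\Y^0N^+$ is a two--sided ideal, and so is its image under $\omega$.

(2) Write $E_j(u)=\sum_kE_{j,k}u^k$. Then
$[E,x^-_{j,0}]=\hbar^{-1}E_{j,-1}+\sum_{r\geq0}\xi_{j,r}E_{j,r}$.

(3) One checks directly that $\sh$ kills \eqref{eq:quad}. By the usual
$\mathfrak{sl}_2$ computation, $S=(\ad x^+_{i,0})^mx^+_{j,k}$ commutes with
$x^-_{i,0}$. As a function of a variable of colour $i$, $\sh(S)$ has at most one
simple pole, so it vanishes by (2). The relations \eqref{eq:serre} are multiples
of $S$ by symmetric polynomials. Finally, the kernel of $\g\to\Y$ meets $\h$
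trivially, and is zero by the Gabber--Kac theorem \cite[Thm.~9.11]{Kac}.
\end{proof}

Via $\sh$, we regard $\Y^\pm_{\pm\beta}$ as a space of rational functions. In
particular, it is a torsion--free $\Lambda_\beta$--module.

\subsection{Non--degeneracy}\label{ss:nondeg}
Let $I^+$ be the left ideal generated by the $x^+_{i,r}$, and $I^-=\omega(I^+)$,
which is a right ideal. Let $\hc:\Y\to\Y^0$ be the projection along $I^-+I^+$.

\begin{lem}\hfill
\begin{enumerate}
\item For each $\beta\in Q_+$ there are $z_\beta^\pm\in\Y^\pm_{\pm\beta}$ such
that $E\mapsto\hc(Ez^-_\beta)$ is injective on $\Y^+_\beta$, and
$F\mapsto\hc(z^+_\beta F)$ is injective on $\Y^-_{-\beta}$.
\item If $y\,\Y^-\subset I^+$ or $\Y^+y\subset I^-$, then $y=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Iterating \eqref{eq:comm} gives, for $w$ of weight $\beta$,
\[\hc\left(E\,x^-_w[p]\right)=\hbar^{-n}\Res_{u_n}\cdots\Res_{u_1}
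\frac{p\cdot\sh(E)\prod_a\xi_{i_a}(u_a)}{\prod_{a<b}\zeta_{i_ai_b}(u_a-u_b)}\]
Fix $M\geq1$, and let $z_{\beta,M}=x_w^-[p]$ with
$p=\prod_au_a^M\prod_{a<b}(u_a-u_b)^2\zeta_{i_ai_b}(u_a-u_b)$. Then
$\hc(Ez_{\beta,M})$ is the image of
$\sh(E)\prod_{a<b}(u_a-u_b)^2\in\Lambda_\beta$ under the linear map
$\prod_au_a^{r_a}\mapsto\prod_a\xi_{i_a,r_a+M}$. This map is injective on
$\Lambda_\beta$. Taking $z_\beta^-=z_{\beta,1}$ and $z^+_\beta=\omega(z^-_\beta)$
proves (1).

For (2), let $y\neq0$. Choose $\beta$ minimal such that $y$ has a non--zero
component $\sum_kF_kc_kE_k$ in $\Y^-\otimes\Y^0\otimes\Y^+_\beta$, with the $E_k$
linearly independent. Modulo $I^+$,
$yz_{\beta,M}=\sum_kF_kc_k\hc(E_kz_{\beta,M})$. This is non--zero once $M$ is so
large that the $c_k$ do not involve any $\xi_{i,r}$ with $r\geq M$. The other
statement follows by applying $\omega$.
\end{proof}

\subsection{Shifts and derivations}
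The shift $\tau_s$ fixes $\h$, and is given by $\tau_s\xi_i(u)=\xi_i(u-s)$ and
$\tau_sx_i^\pm[f]=x_i^\pm[f(v+s)]$. For $h\in\h$, let $D_h$ be the derivation
with
\[D_h(\Y^0)=0\qquad\text{and}\qquad D_hx^\pm_i[f]=\pm\alpha_i(h)x_i^\pm[vf]\]
Both descend to $\Y$. On $\Y^\pm_{\pm\beta}$, $D_h$ is multiplication by
$\pm\sum_a\alpha_{i_a}(h)u_a$. We have $D_{\xi_{i,0}}=\ad t_{i,1}$, so $\g$ and
the $t_{i,1}$ generate $\Y$. For $h\notin\h'$, $D_h$ need not be inner.

\subsection{Category $\cO$}\label{ss:O}
A module is in $\cO$ if $\h$ acts semisimply, with finite--dimensional weight
spaces and with weights in finitely many cones $\mu-Q_+$. Set $V(s)=\tau_s^*V$.

Since $\ad t_{i,1}$ multiplies $f$ by $\pm2d_iv$, the operator $x_i^\pm[f]$ on a
weight space $V_\mu$ depends only on $f$ modulo some non--zero polynomial. It is
therefore defined whenever $f$ is holomorphic near the roots of that polynomial.
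By \eqref{eq:xx}, $\xi_i(u)$ is rational on $V_\mu$. Let $\sigma(V)$ be the
countable set of all these roots, together with the poles of $\xi_i(u)^{\pm1}$.
We say that $s$ is \emph{generic} if it lies outside a suitable countable set.

A vector is \emph{singular} if all $x^+_{i,r}$ kill it. An \emph{$\ell$--weight}
is a character $\lambda$ of $\Y^0$ such that each $\lambda_i(u)=\lambda(\xi_i(u))$
is rational. The $\ell$--weights form a group, by adding on $\h$ and multiplying
the $\lambda_i(u)$. A highest weight module is one generated by a singular vector
of some $\ell$--weight $\lambda$. The \emph{depth} of the weight
$\lambda|_\h-\beta$ is $\hgt\beta$.

On a highest weight $\Yhg$--module $V$, $N^+$ acts by zero and $N^-V$ is a proper
submodule. Hence every simple $\Yhg$--module in $\cO$ is a $\Y$--module.

\begin{lem}
Let $V$ be a highest weight module, and $m\geq0$. If the weight spaces of depth
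$\leq m$ are finite--dimensional, and there is no singular vector of depth $>m$,
then $V\in\cO$. In particular, the simple module $L(\lambda)$ is in $\cO$ for
every $\ell$--weight $\lambda$.
\end{lem}
\begin{proof}
Suppose that the weight spaces of depth $\leq n$ are finite--dimensional, where
$n\geq m$. By \eqref{eq:xix} and induction on the depth, $\xi_i(u)$ is rational
on them. For $v$ of depth $n$,
\[x_j^+[p]x_i^-[f]v=x_i^-[f]x_j^+[p]v+\delta_{ij}\hbar^{-1}\Res_up(u)f(u)\xi_i(u)v\]
Both terms vanish for all $j,p,v$ if $f$ is divisible by a suitable polynomial.
Then $x_i^-[f]v$ is singular, hence zero. So the weight spaces of depth $n+1$ are
finite--dimensional.
\end{proof}

\section{The Drinfeld coproduct}\label{se:D}

\subsection{}
Following \cite{GTL,GTLW}, set $\DD_s(h)=\square h$,
$\DD_s\xi_i(u)=\xi_i(u-s)\otimes\xi_i(u)$, and
\begin{equation}\label{eq:DD}
\begin{aligned}
\DD_sx_i^+[f]&=x_i^+[f(v+s)]^{(1)}+x_i^+\big[f(v)\,\xi_i^{(1)}(v-s)\big]^{(2)}\\
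\DD_sx_i^-[f]&=x_i^-\big[f(v+s)\,\xi_i^{(2)}(v+s)\big]^{(1)}+x_i^-[f]^{(2)}
\end{aligned}
\end{equation}
where $\xi_i(v\pm s)$ is expanded in $s^{-1}$. This defines a homomorphism
$\tY\to(\tY\otimes\tY)\lau$. Indeed, \eqref{eq:xix} is immediate. In
\eqref{eq:xx}, the two terms containing $\xi$ commute, because
$\phi_{ij}(u)\phi_{ji}(-u)=1$. The remaining commutators are the contributions of
$u=s$ and $u=0$ to the residue of $f_1(u)f_2(u)\,\xi_i(u-s)\otimes\xi_i(u)$.

\subsection{}
Let $E\in\F^+_\beta$ and $F\in\F^-_{-\beta}$. Split the variables into a group
$u'$, of colours $i_a$, for the first tensor factor, and a group $u''$, of
colours $j_b$, for the second. Multiplying out \eqref{eq:DD} shows that, after
applying $\sh\otimes\sh$, the corresponding components of $\DD_s(E)$ and
$\DD_s(F)$ are
\begin{equation}\label{eq:DDE}
\prod_b\xi^{(1)}_{j_b}(u''_b-s)\cdot
\frac{\sh(E)(u'+s,u'')}{\prod_{a,b}\zeta_{j_bi_a}(u''_b-u'_a-s)}
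\end{equation}
and
\begin{equation}\label{eq:DDF}
\frac{\sh(F)(u'+s,u'')}{\prod_{a,b}\zeta_{i_aj_b}(u'_a+s-u''_b)}\cdot
\prod_a\xi^{(2)}_{i_a}(u'_a+s)
\end{equation}
Hence $\DD_s$ descends to $\Y$. Checking on generators gives
\begin{equation}\label{eq:cov}
(\tau_a\otimes\tau_b)\DD_s=\DD_{s+a-b}\,\tau_b\qquad\text{and}\qquad
\DD_sD_h=\nabla_h\DD_s
\end{equation}
where $\nabla_h=D_h^{(1)}+D_h^{(2)}+s\ad h^{(1)}$.

\subsection{}
For $V,W\in\cO$, the formulae \eqref{eq:DD} are rational in $s$ on each weight
space of $V\otimes W$. They define a module $V\dt sW\in\cO$ whenever
$\sigma(V)+s$ and $\sigma(W)$ are disjoint. It is clear from \eqref{eq:DD} that
$(V_1\dt{s_1}V_2)\dt{s_2}V_3=V_1\dt{s_1+s_2}(V_2\dt{s_2}V_3)$.

\section{The element $\RR^-(s)$ and the standard coproduct}\label{se:R-}

\subsection{}\label{ss:main}
Let $\mathcal T$ be the algebra of formal sums $\sum_\gamma X_\gamma$, where
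$X_\gamma\in(\Y\otimes\Y_\gamma)\lau$ and $\gamma$ runs over finitely many cones
$\gamma_0+Q_+$. Call $X$ \emph{polynomial} if each $X_\gamma$ is polynomial in
$s$. The \emph{singular part} of $X$ is the sum of its terms of negative degree
in $s$. The elements independent of $s$ form a subalgebra
$\Y\widehat\otimes\Y$, which acts on $V\otimes W$ for all $V,W\in\cO$.

\begin{thm}\hfill
\begin{enumerate}
\item There is a unique element $\RR^-(s)=1+\sum_{\beta>0}\RR^-_\beta(s)$, with
$\RR^-_\beta(s)\in s^{-1}(\Y_{-\beta}\otimes\Y_\beta)\ser$, such that
\[\Delta_s(y)=\RR^-(s)^{-1}\,\DD_s(y)\,\RR^-(s)\]
is polynomial for every $y\in\Y$. The coefficients of $\RR^-_\beta(s)$ lie in
$\Y^-\otimes\Y^+$, and $(\tau_a\otimes\tau_b)\RR^-(s)=\RR^-(s+a-b)$.
\item Write $\RR^-(s)=1+\hbar\sfr/s+O(s^{-2})$ and $\sfr(h)=[h\otimes1,\sfr]$.
Then $\Delta_s=(\tau_s\otimes1)\Delta$, where $\Delta:\Y\to\Y\widehat\otimes\Y$ is
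the coassociative homomorphism given by
\[\Delta(x)=\square x\quad(x\in\g)\qquad\text{and}\qquad
\Delta(t_{i,1})=\square t_{i,1}+\hbar\,\sfr(\xi_{i,0})\]
Moreover, $(\Delta\otimes1)\sfr=\sfr_{13}+\sfr_{23}$ and
$(1\otimes\Delta)\sfr=\sfr_{12}+\sfr_{13}$.
\item $\sfr=\sum_\beta\sfr_\beta$ and $\RR^-(s)$ are determined recursively by
$\sfr_{\alpha_i}=x^-_{i,0}\otimes x^+_{i,0}$, $\sfr_{n\alpha_i}=0$ for $n\geq2$,
and
\begin{align}
(D_h^{(1)}+D_h^{(2)})\,\sfr_\beta&=\hbar\sum_{0<\gamma<\beta}\gamma(h)\,
\sfr_\gamma\sfr_{\beta-\gamma}&&\text{if }\beta(h)=0\label{eq:flat}\\
\nabla_h\RR^-(s)&=\hbar\,\RR^-(s)\,\sfr(h)&&\text{for all }h\in\h\label{eq:rec}
\end{align}
\item For $V,W\in\cO$, $\RR^-_{V,W}(s)$ is rational on each weight space. If
$V\otimes_sW$ denotes the module defined by $\Delta_s$, then
\begin{equation}\label{eq:cocycle}
\RR^-_{V_1,V_2}(s_1)\,\RR^-_{V_1\otimes_{s_1}V_2,V_3}(s_2)
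=\RR^-_{V_2,V_3}(s_2)\,\RR^-_{V_1,V_2\otimes_{s_2}V_3}(s_1+s_2)
\end{equation}
\end{enumerate}
\end{thm}

The proof occupies \ref{ss:exist}--\ref{ss:cocycle}. We abbreviate $\RR^-(s)$ to
$\RR$.

\subsection{Construction of $\RR^-(s)$}\label{ss:exist}
Let $\pi:\Y\otimes\Y\to\Y/I^-\otimes\Y/I^+$ be the projection. Note that
$\pi(XZ)$ depends only on $X$ modulo $I^-\otimes\Y$, and on $Z$ modulo
$\Y\otimes I^+$. The starting point is that
\begin{equation}\label{eq:start}
\pi(\DD_s(y))\text{ is polynomial for every }y\in\Y
\end{equation}
To see this, take $y=FcE$ with $F\in\Y^-$, $c\in\Y^0$ and $E\in\Y^+$. Then
$\pi(\DD_s(y))=\pi\big((1\otimes F)\,\DD_s(c)\,(\tau_sE\otimes1)\big)$.

Let $\RR$ be any series of the form in (1) with coefficients in
$\Y^-\otimes\Y^+$. For homogeneous $E\in\Y^+$ and $F\in\Y^-$, set
\[X(E)=\DD_s(\tau_{-s}E)\,\RR\qquad\text{and}\qquad Z(F)=\RR^{-1}\,\DD_s(F)\]
where $\DD_s$ is extended $\C[s]$--linearly. Let $X_\gamma(E)$ be the component
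of $X(E)$ whose second factor lies in $\Y^+_\gamma$. Let $Z_\gamma(F)$ be the
component of $Z(F)$ whose first factor lies in $\Y^-_{-\gamma}$. Thus
$X_0(E)=E\otimes1$ and $Z_0(F)=1\otimes F$. We choose $\RR_\beta$ by induction so
that, for all $E$ and $F$,
\begin{equation}\label{eq:ab}
\begin{aligned}
&X_\beta(E)\text{ is polynomial modulo }I^-\otimes\Y\\
&Z_\beta(F)\text{ is polynomial modulo }\Y\otimes I^+
\end{aligned}
\end{equation}

Assume that this has been done for all $\gamma<\beta$. Then
\[X_\beta(E)=X^\circ_\beta(E)+(E\otimes1)\RR_\beta\qquad\text{and}\qquad
Z_\beta(F)=Z^\circ_\beta(F)-\RR_\beta(1\otimes F)\]
where $X^\circ_\beta$ and $Z^\circ_\beta$ only involve the $\RR_\gamma$ with
$\gamma<\beta$. Let
\[a(E)\in s^{-1}(\Y/I^-\otimes\Y^+_\beta)\ser\qquad\text{and}\qquad
b(F)\in s^{-1}(\Y^-_{-\beta}\otimes\Y/I^+)\ser\]
be the images of their singular parts. Since $X(E)Z(F)=\DD_s(\tau_{-s}(E)F)$,
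\eqref{eq:start} shows that
$\sum_{0\leq\gamma\leq\beta}\pi(X_\gamma(E)Z_{\beta-\gamma}(F))$ is polynomial.
The terms with $0<\gamma<\beta$ are polynomial by induction. Therefore
\begin{equation}\label{eq:compat}
a(E)(1\otimes F)+(E\otimes1)\,b(F)=0\quad\text{in }(\Y/I^-\otimes\Y/I^+)\ser
\end{equation}

Take $E=z^+_\beta$. The first factor of $a(z_\beta^+)$ has weight zero, so it
lies in $\Y^0$. By Lemma \ref{ss:nondeg}, the map $\hc(z^+_\beta\,\cdot\,)$ has a
linear left inverse $\kappa:\Y^0\to\Y^-_{-\beta}$. Define
\[\RR_\beta=-(\kappa\otimes1)\,a(z^+_\beta)\in s^{-1}(\Y^-_{-\beta}\otimes\Y^+_\beta)\ser\]
Applying $\kappa\otimes1$ to \eqref{eq:compat} gives $b(F)=\RR_\beta(1\otimes F)$
for all $F$. This is the second condition in \eqref{eq:ab}. Substituting back,
\[\big(a(E)+(E\otimes1)\RR_\beta\big)(1\otimes F)=0\]
for all $E$ and $F$. Taking $F=z^-_\beta$ and using Lemma \ref{ss:nondeg} again
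gives $a(E)+(E\otimes1)\RR_\beta=0$ in $(\Y/I^-\otimes\Y_\beta^+)\ser$. This is
the first condition.

\subsection{Polynomiality and uniqueness}\label{ss:poly}

\begin{lem}
Let $W\in\mathcal T$. If $\pi(X(E)WZ(F))$ is polynomial for all $E,F$, then $W$
is polynomial. This applies in particular if $WZ(F)$ is polynomial modulo
$\Y\otimes I^+$ for all $F$.
\end{lem}
\begin{proof}
By \eqref{eq:ab}, polynomial elements satisfy the hypothesis. We may therefore
assume that $W$ equals its singular part. Suppose that $W\neq0$, and let $\gamma$
be minimal with $W_\gamma\neq0$. Then $\pi((E\otimes1)W_\gamma(1\otimes F))$ is a
weight component of $\pi(X(E)WZ(F))$. It is both polynomial and singular, hence
zero. Since $E$ and $F$ are arbitrary, Lemma \ref{ss:nondeg} (2), applied in each
tensor factor, gives $W_\gamma=0$. The last assertion follows from \eqref{eq:ab}.
\end{proof}

We have $X(E)\Delta_s(y)Z(F)=\DD_s(\tau_{-s}(E)\,yF)$. By \eqref{eq:start} and
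the lemma, $\Delta_s(y)$ is polynomial.

Let $\RR'$ be another solution of (1), and $W=\RR'^{-1}\RR$. Then
$WZ(F)=\RR'^{-1}\DD_s(F)$ is congruent modulo $\Y\otimes I^+$ to the polynomial
element $\RR'^{-1}\DD_s(F)\RR'$. So $W$ is polynomial. Since $W=1+O(s^{-1})$, it
equals $1$.

Uniqueness and \eqref{eq:cov} give the translation property in (1). It follows
that $\Delta_s=(\tau_s\otimes1)\Delta$, with $\Delta=\Delta_0$. Since
$\Delta_s(y)$ is polynomial, it can be computed modulo $O(s^{-1})$. Now
$\DD_s(x^\pm_{i,0})=\square x^\pm_{i,0}+O(s^{-1})$ and
$\DD_s(t_{i,1})=\square t_{i,1}+s\,\xi_{i,0}^{(1)}$. This gives the formulae for
$\Delta$ in (2).

\subsection{The recursions}\label{ss:recursions}
Let $W=\RR^{-1}\nabla_h\RR$. By \eqref{eq:cov}, $WZ(F)=Z(D_hF)-\nabla_hZ(F)$,
which is polynomial modulo $\Y\otimes I^+$. So $W$ is polynomial by Lemma
\ref{ss:poly}. Since $W=\hbar\sfr(h)+O(s^{-1})$, this proves \eqref{eq:rec}. If
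$\beta(h)=0$, the coefficient of $s^{-1}$ in the $\beta$--component of
\eqref{eq:rec} is \eqref{eq:flat}.

The coefficient of $s^{-1}$ in $\RR\,\square x^+_{i,0}=\DD_s(x^+_{i,0})\RR$ gives
$[\square x^+_{i,0},\sfr]=\xi_{i,0}\otimes x^+_{i,0}$. In particular,
\[[x^+_{i,0}\otimes1,\sfr_{n\alpha_i}]+[1\otimes x^+_{i,0},\sfr_{(n-1)\alpha_i}]
=\delta_{n1}\,\xi_{i,0}\otimes x^+_{i,0}\]
where $\sfr_0=0$. The space $\Y^-_{-n\alpha_i}$ consists of polynomials, so
$\ad x^+_{i,0}$ is injective on it by Proposition \ref{ss:reduced} (2). This
gives the stated values of $\sfr_{n\alpha_i}$.

If the support of $\beta$ has at least two vertices, there is an $h$ such that
\begin{equation}\label{eq:h}
\beta(h)=0\quad\text{and}\quad\alpha_i(h)\neq0\text{ for some $i$ in the support
of }\beta
\end{equation}
The operator in \eqref{eq:flat} is then multiplication by a non--zero linear
form, so \eqref{eq:flat} determines $\sfr_\beta$. Finally, \eqref{eq:rec} with
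$h=\rho^\vee$ determines $\RR$. This proves (3).

\subsection{Coassociativity}\label{ss:coassoc}
We show by induction on $\beta$ that
\[U_\beta=(\DD_s\otimes1)\sfr_\beta-(\sfr_\beta)_{13}-(\sfr_\beta)_{23}=O(s^{-1})\]
This is clear for $\beta=n\alpha_i$. Otherwise, choose $h$ as in \eqref{eq:h}.
Apply $\DD_s\otimes1$ to \eqref{eq:flat}, and subtract the copies of
\eqref{eq:flat} in positions $13$ and $23$. Let $U_{\beta,\gamma}$ be the
component of $U_\beta$ whose first factor has weight $-\gamma$. By \eqref{eq:cov}
and induction,
\[\Big(\sum_{a=1}^3D_h^{(a)}-s\gamma(h)\Big)U_{\beta,\gamma}
=\hbar\gamma(h)\big[(\sfr_\gamma)_{13},(\sfr_{\beta-\gamma})_{23}\big]+O(s^{-1})\]
If $\gamma(h)\neq0$, comparing leading terms in $s$ gives
$U_{\beta,\gamma}=O(s^{-1})$. If $\gamma(h)=0$, the right--hand side is
$O(s^{-1})$. The operator $\sum_aD_h^{(a)}$ is multiplication by a non--zero
linear form on $\Y^-_{-\gamma}\otimes\Y^-_{\gamma-\beta}\Y^0\otimes\Y^+_\beta$,
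so it is injective, and again $U_{\beta,\gamma}=O(s^{-1})$.

Conjugating by $\RR_{12}$ shows that the polynomial element
$(\Delta_s\otimes1)\sfr$ is $\sfr_{13}+\sfr_{23}+O(s^{-1})$. It therefore equals
$\sfr_{13}+\sfr_{23}$. The same argument in the second factor gives
$(1\otimes\Delta_s)\sfr=\sfr_{12}+\sfr_{13}$. Thus $(\Delta\otimes1)\Delta$ and
$(1\otimes\Delta)\Delta$ both send $t_{i,1}$ to
$\sum_at_{i,1}^{(a)}+\hbar\sum_{a<b}\sfr(\xi_{i,0})_{ab}$. They also agree on
$\g$, which completes the proof of (2).

\subsection{Rationality}
Set $D=D_{\rho^\vee}$ and $\Theta=\hbar\sfr(\rho^\vee)$. Since $D$ need not act on
$V\in\cO$, we introduce a variable $\varepsilon$, and let $y\in\Y$ act on $V$ by
$e^{\varepsilon D}y$. Then $D$ becomes $\partial_\varepsilon$. We have
\[e^{\varepsilon D}x^\pm_{i,r}=\exp(\varepsilon\ad t_{i,1}/2d_i)\,x^\pm_{i,r}\]
so all matrix entries lie in the ring $\cE$ of exponential polynomials in
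$\varepsilon$. The operator $\partial_\varepsilon$ is locally finite on $\cE$. It
follows that $\partial_\varepsilon-l$ is invertible on $\cE\otimes\C(s_1,s_2)$,
for every non--zero linear form $l(s_1,s_2)$.

Let both tensor factors act in this way on $V\otimes W$. Then \eqref{eq:rec}
reads
\[(\partial_\varepsilon-s\hgt\beta)\,\RR_\beta
=\sum_{0<\gamma\leq\beta}\RR_{\beta-\gamma}\Theta_\gamma\]
These equations have a unique solution with entries in $\cE\lau$. By induction,
it is the expansion of a solution with entries in $\cE\otimes\C(s)$. Setting
$\varepsilon=0$ shows that $\RR^-_{V,W}(s)$ is rational.

\subsection{Cocycle equation}\label{ss:cocycle}
Let $K=(\Delta_{s_1}\otimes1)\RR^-(s_2)$,
$K'=(1\otimes\Delta_{s_2})\RR^-(s_1+s_2)$, and
\[\nabla=\sum_{a=1}^3D^{(a)}+(s_1+s_2)\ad\rho^{\vee(1)}+s_2\ad\rho^{\vee(2)}\]
By \eqref{eq:cov} and \eqref{eq:rec},
$\Delta_sD=(\nabla_{\rho^\vee}+\ad\Theta)\Delta_s$. Applying $\Delta_{s_1}\otimes1$
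and $1\otimes\Delta_{s_2}$ to \eqref{eq:rec} therefore gives
\begin{align*}
(\nabla+\ad\Theta_{12})K&=K(\Theta_{13}+\Theta_{23})\\
(\nabla+\ad\Theta_{23})K'&=K'(\Theta_{12}+\Theta_{13})
\end{align*}

Act on $V_1\otimes V_2\otimes V_3$ through $e^{\varepsilon D}$. On components of
weight $(-\beta,\beta-\gamma,\gamma)$, with $\beta,\gamma\in Q_+$, the operator
$\nabla$ is $\partial_\varepsilon-s_1\hgt\beta-s_2\hgt\gamma$. The components of
$K-1$ have $\gamma\neq0$, and those of $K'-1$ have $\beta\neq0$. As before, it
follows that $K$ and $K'$ are expansions of matrices with entries in
$\cE\otimes\C(s_1,s_2)$. The denominators in $K$ are products of terms
$c-s_1\hgt\beta-s_2\hgt\gamma$ with $\gamma\ne0$, so $s_1$ may be given any value
in $K$. Likewise, $s_2$ may be given any value in $K'$.

Now $\RR^-_{12}(s_1)K$ and $\RR^-_{23}(s_2)K'$ both solve
\[\nabla J=J(\Theta_{12}+\Theta_{13}+\Theta_{23})\]
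and both have component $1$ for $\beta=\gamma=0$. Since $\nabla$ is invertible on
all other components, they are equal. Setting $\varepsilon=0$ gives
\eqref{eq:cocycle}.\qed

\section{The abelian $R$--matrix}\label{se:R0}

\subsection{}\label{ss:G}
Let $\mathcal M$ be the multiplicative group of non--zero meromorphic functions
on $\C$, modulo constants. It is a $\Z[q^{\pm1}]$--module via
$(qG)(s)=G(s-\hbar/2)$. We look for a matrix $G=(G_{ij})$ over $\mathcal M$ such
that
\begin{equation}\label{eq:G}
\prod_i\frac{G_{ij}(s-\hbar b_{ik}/2)}{G_{ij}(s+\hbar b_{ik}/2)}=s^{\delta_{jk}}
\qquad\text{and}\qquad
\prod_j\frac{G_{ij}(s-\hbar b_{jk}/2)}{G_{ij}(s+\hbar b_{jk}/2)}=s^{\delta_{ik}}
\end{equation}
In additive notation, this says that $\bfB G=G\bfB$ is the diagonal matrix with
entries $s$.

\begin{lem}
If $\bfB C=1=C\bfB$ for a matrix $C$ over $\Z[\![q,q^{-1}]\!]$, then
\eqref{eq:G} has a solution.
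\end{lem}
\begin{proof}
By Weierstrass' theorem, $\mathcal M$ maps onto the module of locally finite
divisors on $\C$. The kernel is isomorphic to the module $\mathcal H$ of entire
functions modulo constants. For $c\neq0$, the operator $q-c$ is surjective on
entire functions. For $c=1$ this is Guichard's theorem \cite{Gu}, and the general
case follows on multiplying by an exponential. So $\mathcal H$ is divisible, and
therefore injective, over $\mathbb Q[q^{\pm1}]$. By flatness, it is also
injective over $\Z[q^{\pm1}]$.

The divisor map thus has a $\Z[q^{\pm1}]$--linear section. The divisor $[0]$
generates a free submodule, so by injectivity we can arrange that the section
sends $[0]$ to $s$. Identify $\sum_nc_nq^n$ with the divisor
$\sum_nc_n[n\hbar/2]$, and let $G_{ij}$ be the image of $C_{ij}$.
\end{proof}

\subsection{}\label{ss:R0}
Let $G$ solve \eqref{eq:G}, and let $V,W\in\cO$. For generic $s$, define on
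$V_\mu\otimes W_\nu$
\begin{equation}\label{eq:R0}
\RR^0_{V,W}(s)=\exp\sum_{i,j}\oint\!\!\oint\log G_{ij}(s+u-v)\;
t_i'(u)\otimes t_j'(v)\,du\,dv
\end{equation}
Here $t_i'=\xi_i'\xi_i^{-1}$, the contours are small circles around its poles,
and $\oint$ includes the factor $1/2\pi\sqrt{-1}$.

\begin{prop}\hfill
\begin{enumerate}
\item $\RR^0_{V,W}(s)$ is meromorphic on $\C$, and natural in $V$ and $W$.
\item $\flip\circ\RR^0_{V,W}(s)$ is a morphism $V(s)\dt0W\to W\dt0V(s)$.
\item The following hold for generic values of the parameters:
\begin{align*}
\RR^0_{V_1\dt{s_1}V_2,V_3}(s_2)&=\RR^0_{V_1,V_3}(s_1+s_2)\,\RR^0_{V_2,V_3}(s_2)\\
\RR^0_{V_1,V_2\dt{s_2}V_3}(s_1+s_2)&=\RR^0_{V_1,V_3}(s_1+s_2)\,\RR^0_{V_1,V_2}(s_1)
\end{align*}
\item $G^\vee_{ij}(s)=G_{ji}(-s)^{-1}$ also solves \eqref{eq:G}, and gives the
operator $\flip\,\RR^0_{W,V}(-s)^{-1}\flip$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) On a joint generalised eigenspace of $\Y^0$, the residues of $t_i'$ are
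integers $n_{i,a}$ with $\sum_an_{i,a}=0$. Its other polar coefficients are
nilpotent. So \eqref{eq:R0} is the product of the functions
$G_{ij}(s+a-b)^{n_{i,a}n_{j,b}}$ and of a polynomial in derivatives of
$\log G_{ij}$. It is therefore meromorphic, and independent of the branches of
the logarithm and of constant factors in $G_{ij}$. Naturality is clear.

(2) If $\varphi$ is holomorphic near the relevant poles, \eqref{eq:xix} gives
\[\Big[\oint\varphi(u)t_i'(u)\,du,\;x_k^\pm[f]\Big]
=\pm x_k^\pm\Big[f(v)\big(\varphi(v-\hbar b_{ik}/2)-\varphi(v+\hbar b_{ik}/2)\big)\Big]\]
Apply this to the exponent in \eqref{eq:R0}, use \eqref{eq:G}, and note that
$\exp\oint\log(z-v)t'_k(v)\,dv=\xi_k(z)$. As in (1), constants and branches
disappear on exponentiating. We find that conjugation by $\RR^0_{V,W}(s)$ acts by
\begin{align*}
x_k^\pm[f]^{(1)}&\mapsto x_k^\pm\big[f(v)\,\xi_k^{(2)}(v+s)^{\pm1}\big]^{(1)}\\
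x_k^\pm[f]^{(2)}&\mapsto x_k^\pm\big[f(v)\,\xi_k^{(1)}(v-s)^{\mp1}\big]^{(2)}
\end{align*}
and fixes $\Y^0\otimes\Y^0$. This takes \eqref{eq:DD} to the action on
$W\dt0V(s)$.

(3) holds because $\DD_st_i'(u)=t_i'(u-s)^{(1)}+t_i'(u)^{(2)}$, and (4) is a
substitution.
\end{proof}

\subsection{Asymptotic expansion}\label{ss:laplace}
Assume that $\det\bfA\neq0$, and that $\det\bfB(q)$ has leading coefficient
$\pm1$. Choose $z_0$ with $\operatorname{Re}(\hbar z_0)>0$ such that
$\det\bfB(e^{\hbar z/2})$ has no zero on the ray $\ell=\mathbb R_{>0}z_0$. This
excludes only countably many such rays. The matrix $z\bfB(e^{\hbar z/2})^{-1}$ is
even in $z$, equals $(\hbar b_{ij})^{-1}$ at $z=0$, and grows at most
exponentially along $\ell$. On a half--plane $\operatorname{Re}(sz_0)\gg0$,
choose a matrix $L(s)$ with
\[L''(s)=-\int_\ell z\,\bfB(e^{\hbar z/2})^{-1}e^{-sz}\,dz\]

Let $q$ act by $s\mapsto s-\hbar/2$. Then $\bfB L''=L''\bfB=-s^{-2}$. Since
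$\bfB(1)=0$, both $\bfB L'$ and $L'\bfB$ tend to $0$ as
$\operatorname{Re}(sz_0)\to\infty$, so both equal $s^{-1}$. Hence
$G_{ij}=\exp L_{ij}$ satisfies \eqref{eq:G} on a half--plane. Multiply this
equation by the adjugate of $\bfB$. By the assumption on $\det\bfB$, this
expresses $G_{ij}(s)$ as a rational function times a product of integer powers of
the $G_{ij}(s+k\hbar/2)$, $k>0$. So $G$ extends meromorphically to $\C$.

Integrating by parts over large circles,
\[\log\RR^0_{V,W}(s)=-\sum_{i,j}\oint\!\!\oint L''_{ij}(s+u-v)\,t_i(u)\otimes t_j(v)\,du\,dv\]
By Watson's lemma, $\RR^0_{V,W}(s)$ has an asymptotic expansion in $s^{-1}$ in
closed subsectors of $\operatorname{Re}(sz_0)>0$. It begins with
$1+\hbar\Omega_\h/s$, where $\Omega_\h$ is the Cartan part of the Casimir tensor,
and it does not depend on $\ell$. The solution $G^\vee$ is given by the same
integral along $-\ell$. It therefore yields the same expansion in the opposite
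half--plane.

\section{The meromorphic $R$--matrix}\label{se:R}

\subsection{}\label{ss:braid}
A \emph{meromorphic braiding} on $\cO$ is a family of operators $\RR_{V,W}(s)$ on
$V\otimes W$, natural in $V,W\in\cO$, with the following properties. On each
weight space, $\RR_{V,W}(s)$ is meromorphic on $\C$ and generically invertible.
The map $\flip\circ\RR_{V,W}(s)$ is a morphism $V(s)\otimes W\to W\otimes V(s)$.
Finally, the cabling identities
\begin{equation}\label{eq:cable}
\begin{aligned}
\RR_{V_1\otimes_{s_1}V_2,V_3}(s_2)&=\RR_{V_1,V_3}(s_1+s_2)\,\RR_{V_2,V_3}(s_2)\\
\RR_{V_1,V_2\otimes_{s_2}V_3}(s_1+s_2)&=\RR_{V_1,V_3}(s_1+s_2)\,\RR_{V_1,V_2}(s_1)
\end{aligned}
\end{equation}
hold, the first for every value of $s_1$ and the second for every value of
$s_2$. As usual, these properties imply the QYBE.

\begin{thm}\hfill
\begin{enumerate}
\item $\cO$ has a meromorphic braiding if and only if $\bfB C=1=C\bfB$ for some
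matrix $C$ over $\Z[\![q,q^{-1}]\!]$.
\item In that case, it has two meromorphic braidings $\RR^{\uparrow/\downarrow}$
such that
\[\RR^\uparrow_{V,W}(s)^{-1}=\flip\,\RR^\downarrow_{W,V}(-s)\,\flip\]
\item If $\det\bfA\neq0$ and $\det\bfB$ has leading coefficient $\pm1$, they can
be chosen to have the same asymptotic expansion
\[1+\hbar(\sfr+\Omega_\h+\sfr_{21})s^{-1}+O(s^{-2})\]
in closed subsectors of two opposite half--planes.
\end{enumerate}
\end{thm}

\begin{rem}
If $\det\bfB$ has leading coefficient $\pm1$, one can take for $C$ the expansion
of $\bfB^{-1}$ at $q=0$. This is the case if $\min(|a_{ij}|,|a_{ji}|)\leq1$ for
all $i\ne j$, since then $|b_{ij}|<d_i+d_j$ and the diagonal term dominates the
determinant. In rank $2$, it is the case unless $|b_{12}|=d_1+d_2$, that is,
unless $\g$ is of type $A_1^{(1)}$. In that type $\det\bfB=0$, so there is no
$C$.

If $|\bfI|=3$ and $a_{ij}=-2$ for all $i\neq j$, then $\det\bfA=-32$, but the sum
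of two rows of $\bfB$ is divisible by $2$. So there is no $C$ in this case
either.
\end{rem}

\subsection{Existence}
Let $G$ solve \eqref{eq:G}. Put $\RR^+_{V,W}(s)=\flip\,\RR^-_{W,V}(-s)^{-1}\flip$
and
\[\RR^\uparrow_{V,W}(s)=\RR^+_{V,W}(s)\,\RR^0_{V,W}(s)\,\RR^-_{V,W}(s)\]
Define $\RR^\downarrow$ in the same way from $G^\vee$. By Theorem \ref{ss:main},
the maps $\RR^-_{V,W}(s):V\otimes_sW\to V\dt sW$ are natural isomorphisms for
generic $s$, and they form a tensor structure on the identity functor. The
operator $\RR^\uparrow$ is the transport of $\RR^0$ along this tensor structure.
So Proposition \ref{ss:R0} gives the intertwining property, and
\eqref{eq:cable} for generic parameters. This formal step is written out in
\cite[\S7.1]{GTLW}.

To obtain the first identity in \eqref{eq:cable} for every $s_1$, it suffices to
show that its left--hand side is continuous near any given $s_1$, for generic
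$s_2$. For the factors $\RR^\pm$, this was shown in \ref{ss:cocycle}. On a weight
space of $V_1\otimes_{s_1}V_2$, the coefficients of the series $t_i'(u)$ are
polynomial in $s_1$. There are monic polynomials $P_1,P_2$ such that
$P_1(u-s_1)P_2(u)t_i'(u)$ is polynomial in $u$ for generic $s_1$, and hence for
all $s_1$. The contours in \eqref{eq:R0} can therefore be kept fixed while $s_1$
varies slightly. This gives the continuity of $\RR^0$. The second identity is
treated in the same way.

Together with Lemma \ref{ss:G}, this proves the existence statement in (1). Part
(2) follows from Proposition \ref{ss:R0} (4), and (3) from \ref{ss:laplace}.

\subsection{The obstruction}
Conversely, let $\RR$ be a meromorphic braiding. Let $\psi(\lambda,\mu)(s)$ be
its eigenvalue on the top weight space of $L(\lambda)\otimes L(\mu)$. By
naturality, $\RR_{V,W}(s)$ acts by the same scalar on $v\otimes w$, whenever
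$v\in V$ and $w\in W$ are singular of $\ell$--weights $\lambda$ and $\mu$. The
vector $v\otimes w\in V\otimes_aW$ is singular of $\ell$--weight
$\lambda(u-a)\mu(u)$. So \eqref{eq:cable} shows that $\psi$ is multiplicative in
each argument, and that
\begin{equation}\label{eq:psishift}
\psi\big(\lambda(u-a),\mu(u-b)\big)(s)=\psi(\lambda,\mu)(s+a-b)
\end{equation}

Let $\mathsf A_{k,a}$ be the $\ell$--weight which restricts to $\alpha_k$ on
$\h$, and has components $\phi_{ik}(u-a)$. We claim that
\begin{equation}\label{eq:psiA}
\psi(\mathsf A_{k,a},\mu)(s)=\mu_k(a+s)\qquad\text{and}\qquad
\psi(\mu,\mathsf A_{k,a})(s)=\mu_k(a-s)^{-1}
\end{equation}

Consider the Verma module $\Y^-v$ with trivial $\ell$--weight. All its vectors of
depth $1$ are singular. Take the largest submodule which has no vector of depth
$0$, and whose depth $1$ part is spanned by the $x_j^-[f]v$ with $j\neq k$ or
$f(a)=0$. The quotient $V$ has no singular vector of depth $>1$, so $V\in\cO$ by
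Lemma \ref{ss:O}. In $V$ we have $x_k^-[f]v=f(a)v'$, where $v'\neq0$ is singular
of $\ell$--weight $\mathsf A_{k,a}^{-1}$.

Let $w$ be the highest weight vector of $W=L(\mu)$, and let $s$ be generic. The
operators $\RR^\pm_{V,W}(s)$ fix $v\otimes w$ and $v'\otimes w$. Hence the
morphism
\[\flip\circ\RR^+(s)^{-1}\RR(s)\RR^-(s)^{-1}:V(s)\dt0W\to W\dt0V(s)\]
sends $v\otimes w$ to $w\otimes v$, and $v'\otimes w$ to
$\psi(\mathsf A_{k,a},\mu)^{-1}\,w\otimes v'$. Choose $f$ with $f(a+s)=1$ and
$x_k^-[pf]w=0$ for all $p$. By \eqref{eq:DD}, $x_k^-[f]$ sends $v\otimes w$ to
$\mu_k(a+s)\,v'\otimes w$, and $w\otimes v$ to $w\otimes v'$. This proves the
first identity in \eqref{eq:psiA}. The second follows by exchanging the roles of
$V$ and $W$.

Now choose $c,c'\in\C$ such that none of $c,c',c-c'$ lies in $\frac\hbar2\Z$.
Choose $\ell$--weights $\lambda^i$ and $\mu^j$ whose only non--trivial components
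are $\lambda^i_i=u/(u-c)$ and $\mu^j_j=u/(u-c')$. Then
\[\prod_i\frac{\lambda^i(u+\hbar b_{ik}/2)}{\lambda^i(u-\hbar b_{ik}/2)}
=\frac{\mathsf A_{k,0}}{\mathsf A_{k,c}}\]
and similarly for the $\mu^j$, with $c'$ in place of $c$. Put
$\psi_{ij}=\psi(\lambda^i,\mu^j)$. By \eqref{eq:psishift} and \eqref{eq:psiA},
\[\prod_i\frac{\psi_{ij}(s-\hbar b_{ik}/2)}{\psi_{ij}(s+\hbar b_{ik}/2)}
=\theta(s)^{\delta_{jk}}\qquad\text{and}\qquad
\prod_j\frac{\psi_{ij}(s-\hbar b_{jk}/2)}{\psi_{ij}(s+\hbar b_{jk}/2)}
=\theta(s)^{\delta_{ik}}\]
where $\theta(s)=s(s+c-c')/\big((s+c)(s-c')\big)$. On $\frac\hbar2\Z$, the
divisor of $\theta$ is $[0]$. Therefore the matrix
\[C_{ij}=\sum_{n\in\Z}\operatorname{ord}_{s=n\hbar/2}(\psi_{ij})\,q^n\]
satisfies $\bfB C=1=C\bfB$. This completes the proof of Theorem \ref{ss:braid}.
\qed

\subsection{Rational $R$--matrices on simple modules}\label{ss:simple}
The next result requires no condition on $\bfB$. As in finite type \cite{GRW}, it
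rests on generic simplicity.

\begin{thm}
Let $V,W\in\cO$ be simple, with highest weight vectors $v,w$. There is a unique
operator $\mathsf R_{V,W}(s)$, rational on each weight space, which fixes
$v\otimes w$ and is such that $\flip\circ\mathsf R_{V,W}(s)$ is a morphism
$V(s)\otimes W\to W\otimes V(s)$. These operators satisfy the QYBE.
\end{thm}
\begin{proof}
We first show that $V\dt sW$ is simple if $\sigma(V)+s$ and $\sigma(W)$ are
disjoint. Let $U$ be a non--zero submodule. On any weight space, the Chinese
remainder theorem allows us to prescribe $f$ independently near $\sigma(V)+s$ and
near $\sigma(W)$. So $U$ is stable under each of the four terms in \eqref{eq:DD}
separately. Partial fractions applied to $\DD_st'_i(u)$ show that $U$ is stable
under $\xi_{i,r}^{(1)}$ and $\xi^{(2)}_{i,r}$. We may thus cancel the factors
$\xi_i$ in \eqref{eq:DD}, and $U$ is stable under $\Y^\pm\otimes1$ and
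$1\otimes\Y^\pm$. It follows that $U$ contains $v\otimes w$, and then that
$U=V\otimes W$.

For generic $s$, the modules $V(s)\otimes W$ and $W\otimes V(s)$ are therefore
simple with the same highest weight. There is a unique isomorphism between them
which sends $v\otimes w$ to $w\otimes v$. On a weight space, it is determined by
$y(v\otimes w)\mapsto y(w\otimes v)$ for finitely many $y\in\Y^-$. These vectors
are polynomial in $s$, so the isomorphism is rational.

By coassociativity, the two sides of the QYBE give morphisms between the same
triple tensor products. These modules are generically simple, and the two
morphisms agree on the highest weight vector. They are therefore equal.
\end{proof}

\section{The tensor $\sfr$ in indefinite type}\label{se:GNW}

\subsection{}\label{ss:GNW}

\begin{thm}
Let $\g$ be indecomposable of indefinite type. Then $\sfr\neq\Omega^-$. Moreover,
there are simple $V,W\in\cO$ such that the operators \eqref{eq:GNW}, $i\in\bfI$,
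do not commute with each other on $V\otimes W$.
\end{thm}

Since the $t_{i,1}$ commute, \eqref{eq:GNW} defines a coproduct on neither $\Y$
nor $\Yhg$. The proof is given in \ref{ss:low}--\ref{ss:end}.

\subsection{Elements of low degree}\label{ss:low}
Write $\deg E$ for the total degree of the rational function $\sh(E)$.

\begin{lem}
There are $\beta>0$ and a non--zero $E\in\Y^+_\beta$ with $\deg E\leq-\hgt\beta$.
\end{lem}
\begin{proof}
By \cite[Thm.~4.3]{Kac}, there is $\nu=\sum_i\nu_i\alpha_i\in Q_+$ with
$(\nu,\nu)<0$. Choose real numbers $\eta_i$ with $\eta_i-\eta_j\notin\frac12\Z$
for $i\neq j$, and let $T$ be large. For each $i$ and each
$y\in(\eta_i+d_i\Z)\cap[0,T]$, take a \emph{cluster} of $d_i\nu_i$ variables of
colour $i$, and give them the label $y$. Let $u_1,\dots,u_n$ be all these
variables, $y_a$ their labels, and $\beta$ their total weight.

Put $l_{ab}=u_a-u_b+\hbar b_{i_ai_b}/2$ and $\delta=\prod_{a<b}(u_a-u_b)$. For a
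total order $\prec$ on the variables, let $L_\prec=\prod_{a\prec b}l_{ab}$. Then
$\sh(\Y^+_\beta)=\Sym(\mathfrak a/\delta)$, where
$\mathfrak a\subset\C[u_1,\dots,u_n]$ is the ideal generated by the $L_\prec$.
Let
\[P=\{(a,b):a\neq b,\ y_b-y_a<b_{i_ai_b}/2\}\qquad\text{and}\qquad
L_P=\prod_{(a,b)\in P}l_{ab}\]

We claim that $L_P\in\mathfrak a$. It suffices to check this in the local ring of
each point of $\C^n$. Given a point, order the variables by increasing
$\operatorname{Re}(u_a/\hbar)-y_a$, breaking ties by decreasing $y_a$. Suppose
that $a\prec b$ and that $l_{ab}$ vanishes at the point. Then
$y_b-y_a\leq b_{i_ai_b}/2$. Equality would force $i_a=i_b$ and $y_b>y_a$ in a
tie, contrary to our rule. So $(a,b)\in P$, and $L_\prec$ divides $L_P$ locally.
This proves the claim.

Call $\{a,b\}$ \emph{close} if $i_a\neq i_b$ and $|y_a-y_b|<|b_{i_ai_b}|/2$. A
pair within a cluster lies in $P$ in both orders, a close pair in neither order,
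and any other pair in exactly one. Let $f$ be the product of $u_a-u_b$ over the
pairs $a<b$ within clusters, and choose $E$ with $\sh(E)=\Sym(fL_P/\delta)$. Fix
an order on $\bfI$. Up to sign, the top degree part of $\sh(E)$ is
\[\Sym\Big(\prod_{a<b\text{ in a cluster}}(u_a-u_b)^2\Big/
\prod_{\{a,b\}\text{ close},\ i_a<i_b}(u_a-u_b)\Big)\]
This is non--zero. Indeed, all its terms have the same sign at a real point with
distinct coordinates which are ordered by colour.

There are $T/d_i+O(1)$ clusters of colour $i$. Apart from a bounded number, each
is close to exactly $|b_{ij}|/d_j$ clusters of colour $j$. Therefore
\[\deg E+n=T\sum_id_i\nu_i^2-T\sum_{i<j}|b_{ij}|\nu_i\nu_j+O(1)
=\tfrac T2(\nu,\nu)+O(1)\]
which is negative for large $T$.
\end{proof}

\subsection{A primitive element outside $\g$}\label{ss:extra}
Choose $\beta$ minimal in Lemma \ref{ss:low}, and a non--zero $E\in\Y_\beta^+$ of
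minimal degree. Then $\beta$ is not a simple root. Also $\tau_sE=E$, since
differentiating along translations lowers the degree.

Let $0<\gamma<\beta$. By the minimality of $\beta$, every non--zero element of
$\Y^+_{\beta-\gamma}\otimes\Y^+_\gamma$ has total degree at least $2-\hgt\beta$.
The coefficient of $s^k$ in the fraction in \eqref{eq:DDE} lies in this space, and
has degree at most $-\hgt\beta-k$. So it vanishes for $k\geq-1$. Hence
$\sh(E)(u'+s,u'')=O(s^{-2})$ for every proper splitting of the variables. This has
two consequences.

First, $E$ commutes with all $x^-_{j,0}$, by Proposition \ref{ss:reduced} (2). By
\cite[Lemma 1.5]{Kac}, $E\notin\g_\beta$.

Second, $\DD_s(E)=\square E+O(s^{-1})$, so that $\Delta_s(E)=\square E$. Take the
coefficient of $s^{-1}$ in $\RR^-(s)\,\square E=\DD_s(E)\RR^-(s)$. By
\eqref{eq:DDE}, its component in $\Y_0\otimes\Y_\beta$ reads
\[[E\otimes1,\sfr_\beta]=h_\beta\otimes E\qquad\text{where}\qquad
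h_\beta=\sum_a\xi_{i_a,0}\neq0\]
If $\sfr_\beta$ were in $\g_{-\beta}\otimes\g_\beta$, this would force
$E\in\g_\beta$. Hence $\sfr\neq\Omega^-$.

\subsection{}\label{ss:end}
Suppose that the operators \eqref{eq:GNW} commute on every
$L(\lambda)\otimes L(\mu)$. These modules separate the elements of
$\Y^-_{-\beta}\otimes\Y^+_\beta$. This follows from Lemma \ref{ss:nondeg} (1),
because the $\ell$--weights are Zariski dense among the characters of $\Y^0$.
Writing $\Omega^-(h)=[h\otimes1,\Omega^-]$, we get for all $h,h'\in\h'$
\[(D_h^{(1)}+D_h^{(2)})\,\Omega^-(h')-(D_{h'}^{(1)}+D_{h'}^{(2)})\,\Omega^-(h)
+\hbar[\Omega^-(h),\Omega^-(h')]=0\]
If $\beta(h)=0$ and $\beta(h')=1$, the $\beta$--component of this identity is
\eqref{eq:flat}, with $\Omega^-$ in place of $\sfr$.

In indefinite type, no non--trivial combination of simple roots with
non--negative coefficients vanishes on $\h'$ \cite[Thm.~4.3]{Kac}. So $h'$ exists
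for every $\beta>0$. For the same reason, two distinct simple roots are linearly
independent on $\h'$: evaluating at $h_i$ shows that a constant of
proportionality would be negative. So $h$ in \eqref{eq:h} can be chosen in $\h'$.
Since $\Omega^-$ and $\sfr$ agree in the weights $n\alpha_i$, the recursion of
\ref{ss:recursions} gives $\Omega^-=\sfr$. This contradicts \ref{ss:extra}.\qed

\appendix
\section{Comparison with Drinfeld's presentation}\label{se:app}

\subsection{}\label{ss:compare}
Let $Y^\pm_\hbar$ be the image of $\F^\pm$ in $\Yhg$.

\begin{thm}\hfill
\begin{enumerate}
\item Suppose that $R=1+\sum_{\beta>0}R_\beta$, with
$R_\beta\in((Y^-_\hbar)_{-\beta}\otimes(Y^+_\hbar)_\beta)\ser$, is such that
$R^{-1}\DD_s(y)R$ is polynomial for all $y\in\Yhg$. Then $\Yhg=\Y$.
\item $\Yhg=\Y$ if $\g$ is of finite type, of affine type other than $A_1^{(1)}$
and $A_2^{(2)}$, or simply--laced.
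\item $\Yhg\neq\Y$ if $|\bfI|=2$ and $a_{12}=a_{21}=-3$.
\end{enumerate}
\end{thm}

\subsection{Proof of (1)}
The derivations $x_j^\pm[f]\mapsto\pm\delta_{ij}x_j^\pm[v^kf]$ preserve
\eqref{eq:quad} and \eqref{eq:serre}. Hence $\Lambda_\beta$ acts on
$(Y_\hbar^-)_{-\beta}$. Suppose that $\Yhg\ne\Y$. Let $\beta$ be minimal such that
some $F\in N^-_{-\beta}$ is non--zero in $\Yhg$.

By minimality and \eqref{eq:comm}, $F$ commutes with $Y^+_\hbar$ in $\Yhg$. By
minimality and \eqref{eq:DDF}, only the two extreme components of $\DD_s(F)$
survive, so that
\[\DD_s(F)=1\otimes F+\widetilde F\qquad\text{where}\qquad
\widetilde F=\prod_a\xi^{(2)}_{i_a}(u_a+s)\cdot(\tau_sF)^{(1)}\]
Let $I^+$ now denote the left ideal of $\Yhg$ generated by the $x^+_{i,r}$. Modulo
$\Yhg\otimes I^+$, we get $R^{-1}\DD_s(F)R=1\otimes F+\widetilde F$. Since $\Y^0$
embeds in $\Yhg/I^+$, the element $\widetilde F$ is polynomial.

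For $M\geq1$, the coefficient of $\prod_a\xi_{i_a,M}$ in $\widetilde F$ is
$\hbar^n\prod_a(u_a+s)^{-M-1}\cdot\tau_sF$. For large $M$, this is $O(s^{-1})$,
and therefore zero. Multiplying by $\prod_a(u_a+s)^{M+1}$ gives $F=0$, a
contradiction.\qed

\subsection{Proof of (2)}
In the finite and affine cases, an element $R$ as in (1) is constructed in
\cite[Thm.~4.1]{GTLW} and in \cite{AGW} (see properties (P1)--(P3) in \S2 there).
By uniqueness, it then coincides with our $\RR^-(s)$.

Let $\g$ be simply--laced, with $d_i=1$. Let $N'\subset N^+$ be the ideal of
$\F^+$ generated by the $N^+_\gamma$ with $\gamma$ supported on at most two
vertices. Such subdiagrams are of finite type, so $N'$ vanishes in $\Yhg$. It
remains to show that $N'=N^+$. Treat $\hbar$ as a variable of degree $1$. Then
$K_\beta=N^+_\beta/N'_\beta$ is a finitely generated graded
$\Lambda_\beta[\hbar]$--module, and it suffices to show that a power of $\hbar$
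kills it.

Define $K^q_\beta$ in the same way, from the free $\C[q^{\pm1}]$--algebra on
generators $e_{i,k}$, $k\in\Z$. Its shuffle map $\sh^q$ is built from Laurent
polynomials in variables $z_a$, and from $\zeta^q_{ij}(z)=(z-q^{-b_{ij}})/(z-1)$.
Negu\c t proved that, for any symmetric Cartan matrix, the kernel of $\sh^q$ over
$\C(q)$ is generated by quadratic and zig--zag relations, each of which involves
at most two vertices \cite[Thms.~1.4 and 1.9]{Ne1}. So a non--zero polynomial in
$q$ kills $K^q_\beta$.

Put $z_a=e^{u_a}$ and $q=e^{\hbar/2}$, and complete at $u=0$, $\hbar=0$.
Completion is exact on the finitely generated modules involved. The ratio
$c_{ij}(u)=\zeta_{ij}(u)/\zeta^q_{ij}(e^u)$ is a unit in $\C[\![u,\hbar]\!]$. The
map
\[x^+_w[f]\longmapsto e_w\Big[f\prod_{a<b}c_{i_ai_b}(u_a-u_b)\Big]\]
is therefore an isomorphism of the completed weight spaces, and it intertwines
$\sh$ and $\sh^q$. It preserves products, up to a unit which is symmetric in the
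variables of each factor. So it also matches the completions of the two ideals
$N'$.

The completions of $K_\beta$ and $K_\beta^q$ are thus isomorphic, and are killed
by a power of $\hbar$. Being graded, $K_\beta$ embeds in its completion.\qed

\subsection{Proof of (3)}
The following is an additive version of one of the minimal zig--zags of
\cite{Ne1}. Take $d_1=d_2=1$ and $\beta=2\alpha_1+3\alpha_2$. Let $N''\subset\F^+$
be the ideal generated by the $N^+_\gamma$ with $\gamma\not\geq\beta$. It contains
the relations \eqref{eq:quad} and \eqref{eq:serre}. As in Proposition
\ref{ss:reduced} (1), the quotient of $\tY$ by $N''$ and $\omega(N'')$ has a
triangular decomposition, with positive part $\F^+/N''$. So it suffices to show
that $N''_\beta\neq N^+_\beta$.

Consider the points $p_1=0$, $p_2=\hbar$ of colour $1$, and $p_3=-\hbar/2$,
$p_4=\hbar/2$, $p_5=3\hbar/2$ of colour $2$. With indices modulo $5$,
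$\zeta(p_a-p_b)=0$ if and only if $b=a+1$. Define a linear form $\varphi$ on
$\F^+_\beta$ by
\[\varphi(x^+_w[f])=f(p_1,p_5,p_4,p_3,p_2)\quad\text{if }w=(1,2,2,2,1)\]
and by $0$ on all other words. When $\sh$ is evaluated at four consecutive points,
only their decreasing order contributes. So, for $E\in\F^+_{\beta-\alpha_1}$, both
$\varphi(x^+_{1,r}E)$ and $\varphi(Ex^+_{1,r})$ are multiples of values of
$\sh(E)$. It follows that $\varphi(N''_\beta)=0$.

Now complete $\F^+_\beta$ at the point $(p_1,\dots,p_5)$. The result is a free
module over the completed local ring, with a basis indexed by the orderings of the
five points. Let $e_k$ correspond to the ordering $(k,k-1,\dots,k-4)$. Then
$\sh(e_k)$ is a unit times $u_k-u_{k+1}-(p_k-p_{k+1})$. These five linear forms add
up to zero. So there are units $c_k$ such that $\sum_kc_ke_k$ lies in the
completion of $N^+_\beta$. The form $\varphi$ is the coefficient of $e_1$,
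evaluated at the point. Hence $\varphi(N^+_\beta)\neq0$.\qed

\end{document}
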